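\documentclass{amsart}
\usepackage{amssymb}

\newcommand{\rad}{\operatorname{rad}\nolimits}
\newcommand{\Hom}{\operatorname{Hom}\nolimits}
\newcommand{\Ext}{\operatorname{Ext}\nolimits}
\newcommand{\pd}{\operatorname{pd}\nolimits}
\newcommand{\op}{{\operatorname{op}\nolimits}}
\renewcommand{\L}{\Lambda}
\newcommand{\cP}{{\mathcal P}}
\newcommand{\T}{{\mathcal T}}
\newcommand{\Z}{{\mathcal Z}}
\newcommand{\extto}{\xrightarrow}

\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\newtheorem{cor}[lem]{Corollary}
\newtheorem{thm}[lem]{Theorem}
\newtheorem*{Theorem}{Theorem}

\begin{document}

\title{Finitistic dimensions of Koszul algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the finitistic dimension conjecture fails for Koszul
algebras over every field. Our algebra has nine simple modules,
radical sixth power zero and a quadratic Gr\"obner basis, and it has
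graded modules of Loewy length three and projective dimension $3n+2$
for every $n\geq 0$. We also construct such an algebra over which the
finite projective dimensions are not bounded by any computable function
of the dimension of the module. Over a prime field it is undecidable
whether a module over this fixed algebra has finite projective
dimension. The proofs rest on a construction which reproduces the
tensor powers of a bimodule over a finitely presented algebra inside
resolutions over a finite dimensional Koszul algebra.
\end{abstract}

\maketitle

\section*{Introduction and preliminaries}

Let $\L$ be a finite dimensional algebra over a field $k$. The
\emph{finitistic dimension} of $\L$ is the supremum of the projective
dimensions of those finitely generated right $\L$-modules which have
finite projective dimension. The finitistic dimension conjecture,
recorded by Bass \cite{Ba}, asserts that this number is finite. It
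holds for monomial algebras \cite{GKK} and for algebras with radical
cube zero \cite{GZH}, and it was recently disproved by an algebra over
the complex numbers \cite{O}. In this paper we show that it fails for
Koszul algebras, over every field. We know of no earlier
counterexample that is Koszul.

There were reasons to expect Koszul algebras to behave better. Green,
Hartman, Marcos and Solberg \cite{GHMS} showed that, for a Koszul
algebra $\L$, the minimal resolutions of the simple modules determine a
linear resolution of $\L$ as a bimodule. Hence one formula, built from
the structure constants of the Koszul dual, resolves all $\L$-modules.
The conjecture holds for modules with a linear resolution (see
Proposition \ref{prop:linear}). The generalized Nakayama conjecture,
one of its main consequences, holds for positively graded algebras with
semisimple degree zero part \cite{W}. Finally, an algebra with a
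quadratic Gr\"obner basis is a deformation of a quadratic monomial
algebra, and the minimal resolutions of the simple modules over the two
algebras have the same terms. We find that none of this limits the
length of the resolution of a general module.

Before stating the results we fix notation and recall the facts about
Koszul algebras that we use. Quivers are finite and paths are written
from left to right, except in Lemma \ref{lem:fp}. The field $k$ acts
centrally on bimodules, and $(-)^*=\Hom_k(-,k)$. Let $E=kQ/I$ be graded
by path length. A graded $E$-module is \emph{linear} if the $n$-th term
of its minimal graded projective resolution is generated in degree $n$
for all $n$, and $E$ is \emph{Koszul} if $E_0$ is linear. Suppose that
$I$ is generated by its part $I_2$ of degree two. For a path $p$ in $Q$
let $p^*$ be the reversed path in $Q^\op$, and view the elements $p^*$
as the basis dual to the paths. The \emph{quadratic dual} of $E$ is
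$\L=kQ^\op/(I_2^\perp)$. We identify $\L_0$ with $E_0$.

\begin{enumerate}
\item[(K1)] If $I$ has a Gr\"obner basis of homogeneous quadratic
elements for some admissible order, then $E$ is Koszul \cite{GH,P}.
\item[(K2)] If $E$ is Koszul, then so is $\L$, and the dimensions of
the spaces $e\L_ne'$, for vertices $e$ and $e'$, are determined by
those of the spaces $eE_ne'$ \cite[2.9, 2.11]{BGS}.
\item[(K3)] If $E$ is Koszul, then the Koszul complex, with terms
$\L\otimes_{\L_0}E_n^*$, is a minimal projective resolution of $\L_0$
as a left $\L$-module \cite[2.6, 2.8]{BGS}. Thus, for a left
$\L$-module $M$, the groups $\Ext^n_\L(\L_0,M)$ are the cohomology
groups of the complex with terms $E_n\otimes_{E_0}M$ and differential
$u\otimes m\mapsto \sum_\ell u\ell\otimes \ell^*m$, where $\ell$ runs
through the arrows of $Q$.
\end{enumerate}

In the notation of \cite{GHMS}, the space $E_n^*$ is the span of the
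elements $f^n_i$, and the differential in (K3) is given by their
comultiplicative structure. If $\L$ and $M\neq 0$ are finite
dimensional, then the right module $M^*$ satisfies
\begin{equation}\label{eq:pd}
\pd M^*=\sup\{n\mid \Ext^n_\L(\L_0,M)\neq 0\}.
\end{equation}

For a bimodule $\Psi$ over an algebra $R$ and a left $R$-module $W$,
write $\Psi^tW$ for $\Psi\otimes_R\cdots\otimes_R\Psi\otimes_RW$, with
$t$ factors $\Psi$. In Section \ref{sec:koszul} we attach a Koszul
algebra to a bimodule over a finite dimensional algebra whose quiver
has no path of length three. In Section \ref{sec:universal} this is
used to prove the following general result.

\begin{Theorem}
Let $R$ be a finitely presented $k$-algebra, and let $\Psi$ be an
$R$-bimodule which is finitely generated and projective as a right
module. Then there is a Koszul algebra $\L$ with a quadratic Gr\"obner
basis, with $\L_0=k^9$ and $\L_6=0$, such that every non-zero finite
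dimensional left $R$-module $W$ gives rise to a graded right
$\L$-module $F(W)$ of dimension $4\dim_kW$ with
\[\pd F(W)=2+3\sup\{t\geq 0\mid \Psi^tW\neq 0\}.\]
\end{Theorem}

In Section \ref{sec:counter} we find pairs $(R,\Psi)$ for which
tensoring with $\Psi$ performs one step of a counter machine. This
gives our main result.

\begin{Theorem}
Let $k$ be any field. There are Koszul $k$-algebras $\L$ with a
quadratic Gr\"obner basis, with $\L_0=k^9$ and $\L_6=0$, having
respectively the following properties.
\begin{enumerate}
\item[(a)] For every $n\geq 0$ there is a finite dimensional graded
$\L$-module of Loewy length three and projective dimension $3n+2$. In
particular, the finitistic dimension of $\L$ is infinite.
\item[(b)] No computable function $f$ satisfies $\pd M\leq f(\dim_kM)$
for all finite dimensional $\L$-modules $M$ of finite projective
dimension. If $k$ is a prime field, then no algorithm decides whether a
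given finite dimensional $\L$-module has finite projective dimension.
\end{enumerate}
\end{Theorem}

Any prescribed number of terms of a minimal resolution can be computed,
for instance by the method of \cite{GSZ}. By (b) one cannot compute
whether the resolution ends, even over one fixed Koszul algebra.

The idea of turning the number of steps after which a tensor functor
over a finitely presented algebra annihilates a module into a
projective dimension is, as we understand it, that of \cite{O}, and we
do not claim it. No result of \cite{O} is used here. Lemma
\ref{lem:affine} extends Higman's linearization trick \cite{H} from
matrices to complexes of length two. The algebra $\T$ of Section
\ref{sec:counter} is a tensor power of Jacobson's algebra of one-sided
inverses \cite{J}, and the proof of Lemma \ref{lem:fp} follows the
pattern of Morse theory for groups \cite{BB}.

\section{A Koszul algebra attached to a bimodule}\label{sec:koszul}

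In this section we construct a finite dimensional Koszul algebra whose
resolutions record the tensor powers of a given bimodule. Let $B$ be
the quotient, by an admissible ideal, of the path algebra of a quiver
with no path of length three. Let $S\subseteq B$ be the span of the
vertices.

\begin{thm}\label{thm:koszul}
Let $Y$ be a $B$-bimodule which is finitely generated and projective
as a left module. Then there is a Koszul algebra $\L$ with a quadratic
Gr\"obner basis, with $\L_0=S\times S\times S$ and $\L_6=0$, having the
following property. For every complex $N=(N^0\to N^1\to N^2)$ of
finitely generated projective left $B$-modules there is a graded left
$\L$-module $M=M_0\oplus M_1\oplus M_2$, with $M_j\simeq N^j/\rad N^j$,
such that
\begin{equation}\label{eq:ext}
\Ext^i_\L(\L_0,M)\simeq\bigoplus_{j=0}^2
H^j\bigl(Y^{\lceil (i-j)/3\rceil}N\bigr)
\end{equation}
for all $i\geq 3$, and such that $H^2(N)$ is a direct summand of the
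vector space $\Ext^2_\L(\L_0,M)$.
\end{thm}

\begin{proof}
We first construct the Koszul dual of $\L$. Let $A=B\times B\times B$,
and let $c_0,c_1,c_2$ be the identities of the three factors, with
indices read modulo $3$. Let $V=V_0\oplus V_1\oplus V_2$ be the
$A$-bimodule with $V_j=c_jVc_{j+1}$ and
\[V_0=B,\qquad V_1=B,\qquad V_2=Y.\]
Define a graded subalgebra $E$ of the tensor algebra $T_A(V)$ by
\[E_0=S\times S\times S,\qquad
E_n=\underbrace{V\otimes_A\cdots\otimes_AV}_n\quad\text{for }n\geq 1.\]
It is generated by $E_0$ and $E_1$.

Since $Y$ is projective as a left module, there is an
$S$-subbimodule $U_2$ of $Y$ with $Y=B\otimes_SU_2$. Put $U_0=S$ and
$U_1=S$ inside $V_0$ and $V_1$, and let $U=U_0\oplus U_1\oplus U_2$.
Then $V=A\otimes_{E_0}U$, and therefore
\begin{equation}\label{eq:En}
E_n\simeq A\otimes_{E_0}
\underbrace{U\otimes_{E_0}\cdots\otimes_{E_0}U}_n
\quad\text{for }n\geq 1.
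\end{equation}
Choose a basis of $A$ consisting of residue classes of paths, and a
basis of $U$ consisting of elements $u$ with $u=eue'$ for some vertices
$e,e'$. The non-zero products $bu$ of such basis elements form a basis
of $V$. We take them as the arrows of a quiver $Q$, so that $E=kQ/I$.
Call the arrow $bu$ \emph{plain} if $b$ is a vertex, and call a path in
$Q$ \emph{normal} if all its arrows after the first are plain. By
\eqref{eq:En} the normal paths form a basis of $E$.

For each path $p$ of length two that is not normal we therefore have an
element
\begin{equation}\label{eq:rel}
p-\sum_q\gamma_{pq}q
\end{equation}
of $I$, where $q$ runs through the normal paths of length two and
$\gamma_{pq}\in k$. Order the arrows totally with the plain arrows
smallest. Order the paths first by length, and then lexicographically
starting from the last arrow. This order is admissible, and the tip of
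\eqref{eq:rel} is $p$. The paths containing none of these tips are
exactly the normal paths, and they are linearly independent in $E$.
Hence the elements \eqref{eq:rel} form a Gr\"obner basis of $I$. By
(K1) and (K2), both $E$ and its quadratic dual $\L$ are Koszul.

Next we determine a basis of $\L$. The space $I_2^\perp$ has the basis
\begin{equation}\label{eq:dualrel}
q^*+\sum_p\gamma_{pq}p^*,
\end{equation}
with $q$ normal of length two. Order the paths of $Q^\op$ first by
length, and then by the reverse of the order of the corresponding paths
of $Q$. The tip of \eqref{eq:dualrel} is then $q^*$. So $\L$ is spanned
by the paths $w^*$ such that no arrow of $w$ after the first is plain.
These paths form a basis of the quadratic dual of the monomial algebra
defined by the tips $p$. That monomial algebra is Koszul, and, like
$E$, it has the normal paths as a basis. By (K2) the paths $w^*$ above
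form a basis of $\L$, and hence the elements \eqref{eq:dualrel} form a
Gr\"obner basis.

Suppose that such a path $w$ has length six. Among its last five arrows
there are three consecutive ones lying in $V_0$, $V_1$ and $V_2$, in
this order. They have the form $b$, $b'$ and $b''u$, where $b$, $b'$
and $b''$ are composable paths of positive length in the quiver of $B$.
This contradicts the assumption on $B$. Hence $\L_6=0$.

Now let $N$ be a complex as in the statement, and write
$N^j=B\otimes_SM_j$. Regard $M_j$ as an $E_0$-module with $c_jM_j=M_j$.
For $j=0,1$ the differential of $N$ restricts to an $E_0$-linear map
\[M_j\to B\otimes_SM_{j+1}=V\otimes_{E_0}M_{j+1}.\]
Writing it as $m\mapsto\sum_\ell\ell\otimes\ell^*m$ defines an action
of the arrows $\ell^*$ on $M_0$ and $M_1$. We let them act as zero on
$M_2$. Since $N$ is a complex, the composite map from $M_0$ to
$V\otimes_{E_0}V\otimes_{E_0}M_2$ becomes zero in
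$E_2\otimes_{E_0}M_2=N^2$. Thus its image lies in
$I_2\otimes_{E_0}M_2$, which means that $I_2^\perp$ annihilates $M$.
So $M$ is a graded $\L$-module.

The complex in (K3) is the direct sum, over all $n\geq -2$, of the
complexes
\begin{equation}\label{eq:strand}
E_nc_0\otimes_SM_0\to E_{n+1}c_1\otimes_SM_1\to E_{n+2}c_2\otimes_SM_2
\end{equation}
placed in degrees $n$, $n+1$ and $n+2$. Let $n\geq 1$. Then $E_nc_0$ is
the tensor product over $B$ of the last $n$ terms of the sequence
$\ldots,B,B,Y,B,B,Y$. Hence it is the $\lceil n/3\rceil$-th tensor
power of $Y$. The spaces $E_{n+1}c_1$ and $E_{n+2}c_2$ are obtained
from it by tensoring on the right with one and two copies of $B$. Under
these identifications \eqref{eq:strand} is the complex
$Y^{\lceil n/3\rceil}N$. The complexes with $n\leq 0$ lie in degrees at
most two, and \eqref{eq:ext} follows. For $n=0$ the second map of
\eqref{eq:strand} is $N^1\to N^2$, which gives the last claim.
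\end{proof}

\section{A universal complex of length two}\label{sec:universal}

In this section we pass from a bimodule $\Psi$ over a finitely
presented algebra $R$ to a pair $(B,Y)$ as in Section \ref{sec:koszul}.
We take for $B$ the algebra that carries the universal complex of a
certain shape, and we obtain $Y$ by applying the universal property to
a complex over $B$ itself.

After adding generators we may write $R=k\langle G\rangle/K$, where $G$
is finite and $K$ is generated by finitely many elements of degree at
most two, not necessarily homogeneous. Put $X=G\cup\{1\}$.

Let $\cP$ be an additive $k$-category. Denote by $\cP_R$ the category
with the same objects, with morphism spaces
$\Hom_\cP(P,P')\otimes_kR$, and with composition
$(g\otimes r)(f\otimes s)=gf\otimes rs$. A morphism in $\cP_R$ is
\emph{affine} if it has the form $\sum_{x\in X}f_x\otimes x$. We call a
complex $C^0\to C^1\to C^2$ in $\cP_R$ \emph{balanced} if
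$C^1\simeq C^0\oplus C^2$ in $\cP$. The finite presentation of $R$ is
needed only for the next lemma.

\begin{lem}\label{lem:affine}
Every balanced complex $C=(C^0\extto{f}C^1\extto{g}C^2)$ in $\cP_R$ is
homotopy equivalent to a complex $T\to T\oplus T\to T$ with affine
differentials.
\end{lem}

\begin{proof}
Write $f=\sum_wf_w\otimes w$ and $g=\sum_vg_v\otimes v$, where $v$ and
$w$ run through finitely many words in $G$. Since $gf=0$, we have
\begin{equation}\label{eq:gf}
\sum_{v,w}g_vf_w\otimes vw=\sum_jh_j\otimes p_jr_jq_j
\end{equation}
in $\Hom_\cP(C^0,C^2)\otimes_kk\langle G\rangle$, where $p_j$ and $q_j$
are words and $r_j$ is an element of $K$ of degree at most two. Let
$\Omega$ be the set of all words of length at most $n$, where $n$ is so
large that $\Omega$ contains all the words $vw$ above and all words
$p_juq_j$ with $u$ of length at most two. Put
$\Omega'=\Omega\setminus\{1\}$, and set $f_w=0$ and $g_v=0$ for the
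words not yet used.

Let $D$ be the $\Omega'\times\Omega$ matrix over $R$ whose row $xw$,
for $x$ in $G$, has $1$ in column $xw$, has $-x$ in column $w$, and is
zero elsewhere. Let $D'$ be the $\Omega\times\Omega'$ matrix whose
column $vx$ has $1$ in row $vx$, has $-x$ in row $v$, and is zero
elsewhere. The $\Omega'\times\Omega'$ submatrices of $D$ and $D'$ are
unitriangular. Hence $D$ is a split epimorphism whose kernel is given
by the column $(w)_{w\in\Omega}$, and $D'$ is a split monomorphism
whose cokernel is given by the row $(v)_{v\in\Omega}$.

Denote the $\Omega\times\Omega$ matrix units by $[v,w]$. Write $\equiv$
for congruence modulo the vector space of all matrices $HD+D'H'$, where
$H$ and $H'$ have entries in the $k$-span of $X$. Taking for $H$ and
$H'$ matrices with one non-zero entry, we get
\[s[v,xw]\equiv sx[v,w]\qquad\text{and}\qquad [vx,w]\equiv x[v,w]\]
for $s$ in $X$ and $x$ in $G$, whenever the indices lie in $\Omega$. In
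particular $[vx,w]\equiv[v,xw]$, so that $[v,w]\equiv[1,vw]$ if $vw$
is in $\Omega$. For a word $u$ of length at most two, at most two
applications of the first congruence give
\[[1,p_juq_j]\equiv[p_j,uq_j]\equiv u[p_j,q_j].\]
Apply the linear map $w\mapsto[1,w]$ to the second tensor factor of
\eqref{eq:gf}. Since $r_j$ is zero in $R$, we find that
\[\sum_{v,w}g_vf_w\otimes[v,w]\equiv\sum_jh_j\otimes r_j[p_j,q_j]=0.\]
The left hand side is $\tilde g\tilde f$, where
$\tilde f\colon(C^0)^\Omega\to C^1$ is the row $(f_w)$ and
$\tilde g\colon C^1\to(C^2)^\Omega$ is the column $(g_v)$. So there are
affine morphisms $H\colon(C^0)^{\Omega'}\to(C^2)^\Omega$ and
$H'\colon(C^0)^\Omega\to(C^2)^{\Omega'}$ with
$\tilde g\tilde f=HD+D'H'$. Therefore
\[\tilde C\colon\quad (C^0)^\Omega
\extto{\left(\begin{smallmatrix}D\\ \tilde f\\ -H'\end{smallmatrix}\right)}
(C^0)^{\Omega'}\oplus C^1\oplus(C^2)^{\Omega'}
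\extto{\left(\begin{smallmatrix}-H&\tilde g&D'\end{smallmatrix}\right)}
(C^2)^\Omega\]
is a complex. It is balanced, and its differentials are affine.

The summand $(C^2)^{\Omega'}$ and its image under $D'$ form a
contractible subcomplex which splits off in each degree. Factoring it
out replaces the last term by $C^2$. The quotient maps, by $D$ and the
first projection, onto the contractible complex with
$(C^0)^{\Omega'}$ in degrees $0$ and $1$. This map splits in each
degree, and its kernel is $C$. Hence $\tilde C$ is homotopy equivalent
to $C$. Finally, add to $\tilde C$ the identity map of $\tilde C^2$ in
degrees $0,1$ and the identity map of $\tilde C^0$ in degrees $1,2$.
The result has the required form with $T=\tilde C^0\oplus\tilde C^2$.
\end{proof}

We now define $B$. Its quiver has vertices $1,2,3$, arrows $a$ and
$a_{ix}$ from $1$ to $2$, and arrows $b$ and $b_{ix}$ from $2$ to $3$,
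where $i=1,2$ and $x\in X$. Its relations are
\begin{equation}\label{eq:Brel}
\sum_{i=1}^2\sum_{x,x'\in X}\lambda(x'x)\,a_{ix}b_{ix'}=0
\qquad\text{for all linear maps }\lambda\colon R\to k.
\end{equation}
From now on $\cP$ is the category of finitely generated projective left
$B$-modules. Put $P_j=Be_j$, and identify an arrow with the map given
by right multiplication. A complex $C$ in $\cP_R$ and a finite
dimensional left $R$-module $W$ give a complex $C(W)$ in $\cP$, with
terms $C^j\otimes_kW$. This operation preserves homotopy equivalences.

The relations \eqref{eq:Brel} say precisely that
\[N\colon\quad P_1\to P_2\oplus P_2\to P_3,\]
where the two maps have components $\sum_xa_{ix}\otimes x$ and
$\sum_xb_{ix}\otimes x$, is a complex in $\cP_R$. We place it in
degrees $0,1,2$. Let $N'$ be the direct sum of $P_2\extto{b}P_3$ in
degrees $0,1$ and $P_1\extto{a}P_2$ in degrees $1,2$. The complex
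$L=N\oplus N'$ has terms
\[L^0=P_1\oplus P_2,\qquad L^1=P_2\oplus P_2\oplus P_3\oplus P_1,\qquad
L^2=P_3\oplus P_2,\]
so it is balanced. This is the purpose of $N'$: it cancels the class of
$N$ in the Grothendieck group without making the complex longer.

\begin{prop}\label{prop:Y}
Let $\Psi$ be an $R$-bimodule which is finitely generated and
projective as a right module. There is a $B$-bimodule $Y$, finitely
generated and projective as a left module, such that $Y^tN(W)$ is
homotopy equivalent to $L(\Psi^tW)$ for all $t\geq 1$ and all finite
dimensional left $R$-modules $W$.
\end{prop}

\begin{proof}
Write $\Psi=\varepsilon R^d$ for an idempotent $\varepsilon$ in
$M_d(R)$. The left action on $\Psi$ is given by a linear and
multiplicative map $\rho\colon R\to M_d(R)$ with $\rho(1)=\varepsilon$.
Thus $\Psi W=\varepsilon W^d$, with $R$ acting through $\rho$.

Let $\delta$ be the differential of $L$. Since $L$ is balanced, its
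terms also carry a split exact differential $\delta_0$ in $\cP$. Let
$C$ have the terms $(L^j)^d$ and the differential
\[(1\otimes\rho)(\delta)+\delta_0\otimes(1-\varepsilon).\]
Each of the two summands has square zero. Their products vanish, because
$\rho(r)=\varepsilon\rho(r)\varepsilon$ for all $r$. Hence $C$ is a
balanced complex in $\cP_R$. The decomposition
$W^d=\varepsilon W^d\oplus(1-\varepsilon)W^d$ shows that $C(W)$ is the
direct sum of $L(\Psi W)$ and a contractible complex.

By Lemma \ref{lem:affine} the complex $C$ is homotopy equivalent to a
complex $C'=(T\to T\oplus T\to T)$ whose two maps have components
$\sum_x\alpha_{ix}\otimes x$ and $\sum_x\beta_{ix}\otimes x$, for some
endomorphisms $\alpha_{ix}$ and $\beta_{ix}$ of $T$. Define an additive
$k$-linear functor $\Phi\colon\cP\to\cP$ by
\[\Phi(P_j)=T,\qquad \Phi(a_{ix})=\alpha_{ix},\qquad
\Phi(b_{ix})=\beta_{ix},\qquad \Phi(a)=\Phi(b)=1_T.\]
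It respects the relations \eqref{eq:Brel}, since
$\sum\beta_{ix'}\alpha_{ix}\otimes x'x=0$. Let $Y=\Phi(B)$, so that
$\Phi\simeq Y\otimes_B-$.

By construction $\Phi(N(W))=C'(W)$, and $\Phi(N'(W))$ is contractible.
Hence both $\Phi(N(W))$ and $\Phi(L(W))$ are homotopy equivalent to
$L(\Psi W)$, for every $W$. As $\Phi$ preserves homotopy equivalences,
the claim follows by induction on $t$.
\end{proof}

Together with Theorem \ref{thm:koszul} this gives the first theorem of
the introduction.

\begin{thm}\label{thm:simulation}
Let $R$ be a finitely presented $k$-algebra, and let $\Psi$ be an
$R$-bimodule which is finitely generated and projective as a right
module. There is a Koszul algebra $\L$ with a quadratic Gr\"obner
basis, with $\L_0=k^9$ and $\L_6=0$, having the following property.
Every non-zero finite dimensional left $R$-module $W$ gives rise to a
graded right $\L$-module $F(W)$, generated in one degree, of Loewy
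length three and dimension $4\dim_kW$, such that
\[\pd F(W)=2+3\sup\{t\geq 0\mid \Psi^tW\neq 0\}.\]
\end{thm}

\begin{proof}
Apply Theorem \ref{thm:koszul} to the bimodule $Y$ of Proposition
\ref{prop:Y}. Let $M$ be the module attached to the complex $N(W)$, and
put $F(W)=M^*$. Explicitly, $M_0=W$, $M_1=W\oplus W$ and $M_2=W$. The
dual of the arrow $a_{ix}$ in $V_0$ maps $M_0$ to the $i$-th summand of
$M_1$ by multiplication with $x$. The dual of the arrow $b_{ix}$ in
$V_1$ maps that summand to $M_2$ in the same way. All other arrows act
as zero. Taking $x=1$ we see that the socle of $M$ is $M_2$. Hence
$F(W)$ is generated in one degree and has Loewy length three.

The differentials of $N$ and $L$ lie in the radical of $B$. So
$H^2(N(W))$ is non-zero, and $H^2(L(\Psi^tW))$ is non-zero whenever
$\Psi^tW$ is. By Theorem \ref{thm:koszul} and Proposition \ref{prop:Y},
\[\Psi^tW\neq 0\quad\text{implies}\quad\Ext^{3t+2}_\L(\L_0,M)\neq 0\]
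for all $t\geq 0$. Now suppose that $\Psi^{t+1}W=0$. For $i\geq 3t+3$
all the exponents in \eqref{eq:ext} are at least $t+1$, so all the
complexes occurring there are contractible. Thus $\Ext^i_\L(\L_0,M)=0$
for these $i$. The formula follows from \eqref{eq:pd}.
\end{proof}

\section{Unbounded and non-computable projective dimensions}
\label{sec:counter}

In this section we construct the algebras $R$ to which Theorem
\ref{thm:simulation} is applied, and we prove the main result.

Let $\T$ be the $k$-algebra with generators $x_i$ and $y_i$, for
$1\leq i\leq 4$, and relations
\begin{equation}\label{eq:T}
y_ix_i=1,\quad x_ix_j=x_jx_i,\quad y_iy_j=y_jy_i,\quad
y_jx_i=x_iy_j\qquad(i\neq j).
\end{equation}
It is spanned by the monomials $x^\alpha y^\beta$, and it is
$\mathbb{Z}$-graded with $\deg x_i=1$ and $\deg y_i=-1$. The polynomial
ring $k[x_1,\ldots,x_4]$ is a graded left $\T$-module. Here $x_i$ acts
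by multiplication, and $y_i$ divides a monomial by $x_i$ if this is
possible and annihilates it otherwise. Let $W_n$ be the part of degree
$n$ of this module. It is a finite dimensional $\T_0$-module, and it is
non-zero if and only if $n\geq 0$. Put
\[p=\prod_{i=1}^4(1-x_iy_i).\]
This is a product of commuting idempotents, and $px_i=0=y_ip$ for all
$i$. It follows that $p$ is a central idempotent of $\T_0$. The next
lemma shows that the modules $W_n$ behave as a counter.

\begin{lem}\label{lem:counter}
The $\T_0$-bimodules $\T_1$, $\T_{-1}$ and $p\T_0$ are finitely
generated and projective as right modules. For $n\geq 0$ we have
$\T_{\pm1}\otimes_{\T_0}W_n\simeq W_{n\pm1}$, while
$p\T_0\otimes_{\T_0}W_n$ is $W_0$ for $n=0$ and zero for $n>0$.
\end{lem}

\begin{proof}
The claims about $p\T_0$ are immediate. Let $d=\pm1$. Suppose that
there are finitely many elements $u_i$ in $\T_d$ and $v_i$ in
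$\T_{-d}$ such that $\sum u_iv_i$ acts from the left as the identity on
$\T_d$ and on $W_{n+d}$. By the dual basis lemma $\T_d$ is then
finitely generated and projective as a right module. Moreover,
$w\mapsto\sum u_i\otimes v_iw$ is inverse to the multiplication map
$\T_d\otimes_{\T_0}W_n\to W_{n+d}$. For $d=-1$ we use $y_1x_1=1$. For
$d=1$ we use
\[\sum_{i=1}^4\Bigl(\prod_{j<i}(1-x_jy_j)\Bigr)x_i\cdot y_i=1-p,\]
together with $p\T_1=0$ and $pW_{n+1}=0$.
\end{proof}

To apply Theorem \ref{thm:simulation} we need a finite presentation.
Let $\T'$ be the algebra of $3\times3$ matrices whose $(m,n)$-entry
lies in $\T_{m-n}$, for $0\leq m,n\leq 2$.

\begin{lem}\label{lem:fp}
The algebra $\T'$ is finitely presented and Morita equivalent to
$\T_0$. The $\T_0$-module $W_n$ corresponds to the $\T'$-module
$W_{n-2}\oplus W_{n-1}\oplus W_n$.
\end{lem}

\begin{proof}
In this proof paths are composed from right to left. Let $\Z$ be the
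$k$-category with the integers as objects and with $\T_{m-n}$ as the
morphisms from $n$ to $m$. It is presented by arrows
$x_i\colon n\to n+1$ and $y_i\colon n+1\to n$, with the relations
\eqref{eq:T} at every vertex. The algebra $\T'$ is the algebra of the
full subcategory on $0,1,2$. Since $y_1x_1=1$, the objects $0$ and $1$
are retracts of $2$. This gives the Morita equivalence and the claim
about $W_n$.

Let $\Z[a,b]$ be the category presented by those arrows and relations
that involve only vertices in the interval $[a,b]$. We show that, for
$b-a\geq 2$, the natural functors from $\Z[a,b]$ to $\Z[a,b+1]$ and to
$\Z[a-1,b]$ are fully faithful. As $\Z$ is the direct limit of these
categories, it follows that $\Z[0,2]\to\Z$ is fully faithful, and so
$\T'$ is finitely presented.

In each case we assign a morphism $\pi(w)$ of $\Z[a,b]$ to every path
$w$ of the larger quiver with both ends in $[a,b]$. This is done by
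replacing each subpath of length two whose middle vertex is the new
vertex by a path inside $[a,b]$ that is equal to it in the larger
category. The existence of such replacements gives fullness. For
faithfulness we must check that $\pi(w)$ does not change when one of
the new relations is applied to $w$.

First we add the vertex $b+1$. Replace the path $y_jx_i$ at $b$ by
$x_iy_j$ if $i\neq j$, and by $1$ if $i=j$. The new relations that
start and end at $b$ are respected by definition. A subpath $x_ix_j$
ending at $b+1$, with $i\neq j$, is followed by some arrow $y_l$. If
$l\notin\{i,j\}$, then
\[\pi(y_lx_ix_j)=x_iy_lx_j=x_ix_jy_l\]
by a relation inside $[b-2,b]$, and this is symmetric in $i$ and $j$.
If $l=i$, then $\pi(y_ix_ix_j)=x_j=x_jy_ix_i=\pi(y_ix_jx_i)$, and the
case $l=j$ is the same. The relations $y_iy_j=y_jy_i$ starting at $b+1$
are treated by reversing paths and interchanging $x$ and $y$.

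Now we add the vertex $a-1$. For $i\neq j$ replace the path $x_iy_j$ at
$a$ by $z_{ij}=y_jx_i$. For $l\notin\{i,j\}$ the relations inside
$[a,a+2]$ give $x_ly_jx_i=y_jx_lx_i=y_jx_ix_l=x_iy_jx_l$, that is,
\begin{equation}\label{eq:z}
x_lz_{ij}=x_iy_jx_l.
\end{equation}
Replace the path $x_iy_i$ at $a$ by $z_{ii}=z_{im}z_{mi}$, where
$m\neq i$. If $l\notin\{i,m\}$, then \eqref{eq:z} gives
$x_lz_{im}z_{mi}=x_iy_ix_l$, and hence $z_{im}z_{mi}=y_lx_iy_ix_l$.
Since there are four indices, one $l$ serves for any two choices of
$m$. Therefore $z_{ii}$ does not depend on $m$, and \eqref{eq:z} holds
also for $i=j$ and all $l\neq i$.

Let $w$ be a path inside $[a-1,a+1]$, with ends in $[a,a+1]$, in which
the index $l$ does not occur. Let $w^+$ be the same word with all
vertices increased by one. By \eqref{eq:z} and the commutation
relations, $x_l\pi(w)=w^+x_l$. Thus $\pi(w)=y_lw^+x_l$. When the new
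relations are extended by the adjacent arrows so as to have their ends
in $[a,b]$, they become
\[x_iy_j=y_jx_i,\qquad x_hy_ix_iy_j=x_hy_j,\]
\[x_ix_jy_h=x_jx_iy_h,\qquad x_hy_iy_j=x_hy_jy_i.\]
Each of these equations $v=w$ involves at most three indices, so we may
choose an index $l$ not occurring in it. The equation $v^+=w^+$ holds
by a relation inside $[a,a+2]$. Hence $\pi(v)=\pi(w)$, as required.
\end{proof}

A $k$-linear Morita equivalence preserves finite dimensional modules,
tensor products, and the property of a bimodule of being finitely
generated and projective on the right. So Theorem \ref{thm:simulation}
applies to bimodules and modules over $\T_0$, once they are transported
to $\T'$.

\begin{thm}\label{thm:findim}
Over every field $k$ there is a Koszul algebra $\L$ with a quadratic
Gr\"obner basis, with $\L_0=k^9$ and $\L_6=0$, which for every
$n\geq 0$ has a finite dimensional graded right module of Loewy length
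three and projective dimension $3n+2$. In particular, the finitistic
dimension of $\L$ is infinite.
\end{thm}

\begin{proof}
Take $\Psi=\T_{-1}$. By Lemma \ref{lem:counter} we have
$\Psi^tW_n\simeq W_{n-t}$, which is non-zero exactly when $t\leq n$.
Now apply Lemma \ref{lem:fp} and Theorem \ref{thm:simulation}.
\end{proof}

Using all three bimodules of Lemma \ref{lem:counter} we obtain more.
Recall that a \emph{counter machine} has a finite set $\Sigma$ of
states and a finite number $c$ of counters, each holding a non-negative
integer. Each state $q$ carries one instruction of one of the following
types.
\begin{enumerate}
\item[(i)] Increase a specified counter by one and go to a state $q'$.
\item[(ii)] If a specified counter is positive, decrease it by one and
go to a state $q'$. Otherwise go to a state $q''$.
\item[(iii)] Halt.
\end{enumerate}
A \emph{configuration} is a tuple $(q;n_1,\ldots,n_c)$. Its
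\emph{running time} is the number of steps, possibly infinite, needed
to reach a halting state. There is a counter machine for which the set
of configurations with finite running time is not recursive
\cite[Chapters 11 and 14]{M}.

\begin{thm}\label{thm:machine}
For every counter machine and every field $k$ there is a Koszul algebra
$\L$ with a quadratic Gr\"obner basis, with $\L_0=k^9$ and $\L_6=0$,
and for each configuration $s$ a finite dimensional graded right
$\L$-module $F_s$, such that $\pd F_s=3t+2$, where $t$ is the running
time of $s$. The dimension of $F_s$ is computable from $s$. If $k$ is a
prime field, then so are the matrices by which the arrows act on $F_s$.
\end{thm}

\begin{proof}
Let $R=\prod_{q\in\Sigma}R_q$, where each $R_q$ is the tensor product
over $k$ of $c$ copies of $\T_0$. Replacing $\T_0$ by $\T'$ gives a
Morita equivalent algebra $R'$. It is finitely presented, by Lemma
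\ref{lem:fp} and since finite products and tensor products preserve
this property. For $s=(q;n_1,\ldots,n_c)$ let $W_s$ be the $R_q$-module
$W_{n_1}\otimes_k\cdots\otimes_kW_{n_c}$.

Let $q$ be a state of type (i) or (ii), and let $Z$ be a
$\T_0$-bimodule. Denote by $Z(q',q)$ the $R_{q'}$-$R_q$-bimodule which
is the tensor product of $Z$, in the position of the counter specified
by $q$, and of $\T_0$ in the other positions. Let
$\Psi=\bigoplus_q\Psi_q$, where $\Psi_q$ is
\[\T_1(q',q),\qquad \T_{-1}(q',q)\oplus(p\T_0)(q'',q),\qquad 0\]
for $q$ of type (i), (ii), (iii), respectively. By Lemma
\ref{lem:counter}, $\Psi$ is finitely generated and projective as a
right module. By the same lemma $\Psi W_s=0$ if the state of $s$ is
halting, and otherwise $\Psi W_s\simeq W_{s'}$, where $s'$ is the
configuration following $s$. Hence $\sup\{t\mid\Psi^tW_s\neq 0\}$ is
the running time of $s$.

Let $W'_s$ be the $R'$-module corresponding to $W_s$, and put
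$F_s=F(W'_s)$ with $F$ as in Theorem \ref{thm:simulation}. This module
has the required projective dimension. By Lemma \ref{lem:fp}, the
module $W'_s$ has an explicit basis of tensor products of monomials.
Over a prime field the action of a fixed finite set of generators of
$R'$ on this basis is computable. The description of $F$ in the proof
of Theorem \ref{thm:simulation} now gives the last two claims.
\end{proof}

As a consequence we obtain part (b) of the main result.

\begin{cor}\label{cor:undecidable}
Over every field $k$ there is a Koszul algebra $\L$ with a quadratic
Gr\"obner basis, with $\L_0=k^9$ and $\L_6=0$, such that no computable
function $f$ satisfies $\pd M\leq f(\dim_kM)$ for all finite
dimensional right $\L$-modules $M$ of finite projective dimension. If
$k$ is a prime field, then it is undecidable whether a finite
dimensional $\L$-module, given by matrices, has finite projective
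dimension.
\end{cor}

\begin{proof}
Apply Theorem \ref{thm:machine} to a machine whose set of
configurations with finite running time is not recursive. A function
$f$ as in the statement would let us decide whether $s$ has finite
running time, by running the machine for $f(\dim_kF_s)$ steps. An
algorithm for finiteness of projective dimension, applied to $F_s$,
would decide the same question.
\end{proof}

We end by discussing how far these examples can be improved. The
modules $F(W)$ are generated in one degree, but the following standard
argument shows that they cannot be replaced by linear modules.

\begin{prop}\label{prop:linear}
Let $\L$ be a Koszul algebra with $\L_0=k^r$ and $\L_{d+1}=0$. A
finitely generated linear $\L$-module of finite projective dimension
has projective dimension at most $rd$.
\end{prop}

\begin{proof}
Let $M$ be such a module. Let $H(z)$ be the $r\times r$ matrix of
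Hilbert series of the spaces $e\L e'$, and let $h(z)$ be the row of
Hilbert series of the spaces $Me'$. Their entries are polynomials of
degree at most $d$, and $H(0)$ is the identity matrix. The linear
resolution of $M$ gives $h(z)=\beta(z)H(z)$ for a row $\beta(z)$ of
polynomials whose largest degree is $\pd M$. Multiplying by the
adjugate of $H(z)$ shows that $\beta(z)\det H(z)$ has degree at most
$rd$. Since $\det H(z)\neq 0$, the claim follows.
\end{proof}

The Loewy length three of the modules in Theorem \ref{thm:findim} is
the smallest possible, because over any finite dimensional algebra the
finite projective dimensions of the modules of Loewy length at most two
are bounded \cite{IT}. As for the algebra, the finitistic dimension is
finite when $\L_3=0$ by \cite{GZH}. We do not know whether the
condition $\L_6=0$ can be improved to $\L_5=0$ or $\L_4=0$.

\end{document}
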